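# Tensor products of non-restricted modules for a quantum group and the homology of Springer fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexified Grothendieck ring of all finite-dimensional modules over the De Concini–Kac quantized enveloping algebra of any simple type at a root of unity of odd, very good order. It is a sum of homology groups of Springer fibers in partial flag manifolds, and the tensor product becomes the intersection product of cycles. The isomorphism is given by an analogue of Weyl's character formula. This determines the composition factors of the tensor product of two modules with arbitrary central characters.

## 1. Introduction

### 1.1

There are two basic problems about a De Concini–Kac quantized enveloping algebra $U$ at a root of unity [DK]: to describe the irreducible modules, and to decompose their tensor products.

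The first problem is the subject of Lusztig's conjecture [L2]. Tanisaki attacked it in [T1]–[T5] by means of $D$-modules on the quantized flag manifold, following the modular theory of [BMR], [BM] (see also [BK]). He settled it when the order of the root of unity is a prime power [T4], and in type $A$ [T5], under standard restrictions on that order.

Much less is known about the second problem. Arnaudon [Ar] treated $\mathfrak{sl}_2$. De Concini, Procesi, Reshetikhin and Rosso [DPRR] treated generic modules in all types, and found that all irreducible modules with the appropriate Frobenius central character occur with the same multiplicity. Generic modules, however, do not see the Springer fibers which govern Lusztig's conjecture.

In this paper we determine the composition factors of a tensor product with no assumption on the central characters.

### 1.2

Let $G$ be a simply connected simple algebraic group over $\mathbf C$ of rank $r$, with $N$ positive roots. Fix opposite Borel subgroups $B^\pm$ and put $H=B^+\cap B^-$. Let $\Lambda$, $Q$, $W$ be the weight lattice, the root lattice and the Weyl group. Let $\zeta\in\mathbf C$ be a primitive $\ell$-th root of unity.

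**Assumption 1.1.** The integer $\ell>1$ is odd and prime to $|\Lambda/Q|$. It is prime to $3$ if $G$ is exceptional, and prime to $5$ if $G$ is of type $E_8$.

We allow $\ell$ to be smaller than the Coxeter number.

Let $U$ be the De Concini–Kac algebra at $\zeta$, with generators $e_i$, $f_i$, $k_\mu$ ($\mu\in\Lambda$). Its Frobenius center is the Hopf algebra $\mathbf C[K]$. Here $K$ is the group of pairs $x=(x_+,x_-)\in B^+\times B^-$ whose components in $H$ are inverse to each other. For $x\in K$ let $U_x$ be the corresponding finite-dimensional quotient of $U$. Let $R(x)$ be the complexified Grothendieck group of finite-dimensional $U_x$-modules. The tensor product gives maps $R(x)\otimes R(y)\to R(xy)$, and $\bigoplus_xR(x)$ is the complexified Grothendieck ring of $U$. Put $\kappa(x)=x_+x_-^{-1}\in G$. Then
$$
\kappa(xy)=\kappa(x)\cdot x_-\kappa(y)x_-^{-1}.\tag{1.1}
$$

In Lemma 2.1 we choose a set $\Xi\ni0$ of dominant weights representing the $W$-orbits in $\Lambda/\ell\Lambda$. For $\lambda\in\Xi$ let $\mathcal P_\lambda$ be the partial flag manifold attached to the simple roots orthogonal to $\lambda$. Let $\mathcal P_\lambda^g$ be the fixed point set of $g\in G$. Intersection of cycles in the manifold $\mathcal P_\lambda$ gives a product
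$$
H_*(\mathcal P_\lambda^{g_1})\otimes H_*(\mathcal P_\lambda^{g_2})\to H_*(\mathcal P_\lambda^{g_1}\cap\mathcal P_\lambda^{g_2})\to H_*(\mathcal P_\lambda^{g_1g_2}),\qquad a\otimes b\mapsto a\cdot b .
$$
Our main result is the following.

**Theorem 1.2.** *There are linear isomorphisms*
$$
\mathrm{Ch}=(\mathrm{Ch}_\lambda):R(x)\xrightarrow{\ \sim\ }\bigoplus_{\lambda\in\Xi}H_*(\mathcal P_\lambda^{\kappa(x)})\qquad(x\in K)
$$
*such that for all $x,y\in K$, all finite-dimensional $U_x$-modules $M$ and all finite-dimensional $U_y$-modules $M'$ we have*
$$
\mathrm{Ch}_\lambda(M\otimes M')=\mathrm{Ch}_\lambda(M)\cdot(x_-)_*\mathrm{Ch}_\lambda(M').
$$

The map $\mathrm{Ch}$ is explicit. Theorem 6.2 gives it as a sum over $W$ divided by a Weyl denominator. The component $\mathrm{Ch}_0$ is the dimension. Formulas for individual multiplicities are given in 6.3.

One consequence is that the uniform behavior found in [DPRR] holds far beyond the generic case.

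**Corollary 1.3.** *Let $M_i$ be a finite-dimensional $U_{x_i}$-module for $1\le i\le k$, and put $x=x_1\cdots x_k$. Assume one of the following.*

(a) *No proper parabolic subgroup of $G$ contains all of $\kappa(x_1),\kappa(x_1x_2),\dots,\kappa(x)$.*

(b) *Some $\kappa(x_i)$ is regular, and some $\kappa(x_j)$ with $j\ne i$ is not central.*

(c) *More than $N$ of the elements $\kappa(x_i)$ are not central.*

*Then in $R(x)$ we have*
$$
[M_1\otimes\dots\otimes M_k]=\ell^{-\dim G}\prod_i\dim M_i\cdot[U_x].
$$

### 1.3

We outline the proof. Tanisaki [T1] constructed an Azumaya algebra $\mathcal D$ on a variety $\mathcal V$ which is étale over the Grothendieck resolution of $G$. We first prove the formula for $R\Gamma(\mathcal V,\mathcal D)$ conjectured in the introduction of [T2] (Theorem 5.1). In type $A$ this formula follows from the Koszul resolution of [T5]. Our argument uses Grothendieck duality and smallness instead, in the spirit of Kempf's criterion for rational singularities.

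It follows that $R(x)$ embeds in the homology of a fiber of $\mathcal V$. Moreover, the tensor product is induced by a single algebraic cycle, defined for all $(x,y)$ at once. We do not compute this cycle. Instead we show that, up to an obvious normalization, the intersection product is the only operation which such a cycle can induce (Proposition 4.4). The trivial module then fixes the normalization.

The convolution formalism we use is that of [CG]. The vanishing argument in Section 4 is of the kind used by Lusztig to separate series of character sheaves [L1].

### 1.4

Assume in this paragraph that $\ell$ exceeds the Coxeter number. By [T2], Theorem 5.1 implies the derived localization theorem for regular Harish-Chandra central characters. As explained in [T5, 1.1, 1.5], this is the input needed to apply [T4] when $\ell$ is not a prime power. Thus, for $\kappa(x)$ unipotent, the irreducible modules in a regular block come from Lusztig's canonical basis, and Theorem 6.2 expresses their characters $\mathrm{Ch}$ in terms of that basis. Our proofs do not use these facts.

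### 1.5

Theorem 1.2 concerns composition factors. It does not give the indecomposable summands of a general tensor product. Also, we work over $\mathbf C$, and we do not prove the stronger statement [T5, Conjecture 1.1] on the induction functor.

### 1.6

Section 2 collects the known results on $U$ and $\mathcal D$ which we need. Sections 3 and 4 are purely geometric. Section 5 relates $R(x)$ to homology. The main theorem and its consequences are proved in Section 6.

### 1.7

We put $n=\dim G$. We write $H_*$ for Borel–Moore homology and $H^*$ for cohomology, both with complex coefficients. On a smooth variety we identify them by Poincaré duality. We denote by $\tau$ the Riemann–Roch map of Baum–Fulton–MacPherson from the complexified Grothendieck group of coherent sheaves to $H_*$ [F, Chapters 18, 19]. The fiber of a morphism $X\to S$ at $s$ is denoted by $X_s$.

## 2. Quantized enveloping algebras

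### 2.1

Let $\Delta^+$ be the set of positive roots, $\{\alpha_i\}_{i\in I}$ the simple roots, and $\rho$ the half sum of $\Delta^+$. Normalize the invariant form so that $(\alpha,\alpha)=2$ for short roots. For $a\in|\Lambda/Q|^{-1}\mathbf Z$ we take $\zeta^a$ to be an $\ell$-th root of unity. Define $\zeta^\mu\in H$ for $\mu\in\Lambda$ by $\lambda(\zeta^\mu)=\zeta^{(\lambda,\mu)}$. Write $H[k]$ for the $k$-torsion subgroup of $H$. By Assumption 1.1 the map $\mu\mapsto\zeta^\mu$ induces $\Lambda/\ell\Lambda\cong H[\ell]$.

For $J\subset I$ we have the Weyl subgroup $W_J$, its positive roots $\Delta_J^+$, and the parabolic subgroup $P_J\supset B^-$. Let $\mathcal P_J$ be the variety of conjugates of $P_J$, and put
$$
\mathcal B=\mathcal P_\emptyset,\qquad \tilde G_J=\{(g,P)\in G\times\mathcal P_J\mid g\in P\},\qquad \tilde G=\tilde G_\emptyset .
$$
For a dominant weight $\lambda$ and $J=\{j\mid(\lambda,\alpha_j)=0\}$ we replace the subscript $J$ by $\lambda$. The weight $\lambda$ defines a character $\lambda_P$ of each $P\in\mathcal P_\lambda$.

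**Lemma 2.1.** *There is a set $\Xi\ni0$ of dominant weights such that the map*
$$
\bigsqcup_{\lambda\in\Xi}W/W_\lambda\to\Lambda/\ell\Lambda,\qquad wW_\lambda\mapsto w\lambda,
$$
*is bijective.*

*Proof.* Any class in $\Lambda/\ell\Lambda=Q/\ell Q$ has a representative $\mu\in Q$. The stabilizer of the class is the image of the stabilizer of $\mu$ in the affine Weyl group $W\ltimes\ell Q$. Hence it is generated by the reflections attached to
$$
\Theta=\{\alpha^\vee\mid\langle\mu,\alpha^\vee\rangle\in\ell\mathbf Z\}.
$$
The torsion of the quotient of the coroot lattice by $\mathbf Z\Theta$ involves only bad primes [SS, I.4], and these do not divide $\ell$. So $\Theta$ contains every coroot in $\mathbf Q\Theta$. After conjugating by $W$ we may therefore assume that $\Theta$ is spanned by simple coroots. Now take the representative $\lambda$ with $0\le\langle\lambda,\alpha_i^\vee\rangle<\ell$ for all $i$. ∎

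### 2.2

The group $\tilde W=W\ltimes H[2]$ acts on $H$. Put $m=|\tilde W|$. We use the following facts.

**(U1)** $U$ is free of rank $\ell^n$ over the central Hopf subalgebra $\mathbf C[K]$ ([DK], [DP]).

**(U2)** The Harish-Chandra center $Z_{\rm Har}$ is $\mathbf C[H]^{\tilde W}$. The whole center is the coordinate algebra of $K\times_{H/W}(H/\tilde W)$. Here $K\to H/W$ is $\kappa$ followed by the Steinberg map, and $H/\tilde W\to H/W$ is induced by $t\mapsto t^{2\ell}$ ([DP]; see [T1, Section 1]).

**(U3)** $U$ has finite global dimension, and it is an Azumaya algebra of rank $\ell^{2N}$ over the smooth locus of its center ([BG]).

Our coordinate on $H$ is that of [T1] multiplied by $\zeta^\rho$. This makes the action of $W$ the untwisted one.

By [S2], $\mathbf C[H]$ is free of rank $m$ over $Z_{\rm Har}$. Hence $\tilde U=U\otimes_{Z_{\rm Har}}\mathbf C[H]$ is isomorphic to $U^{\oplus m}$ as a $U$-bimodule.

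We embed $H[2]$ in $K$ by $\epsilon\mapsto(\epsilon,\epsilon)$. The map $\kappa$ is a Galois covering of the open subset $B^+B^-$ of $G$, with deck transformations $x\mapsto x\epsilon$.

### 2.3

For $B\in\mathcal B$ and $g\in B$ let $g_B\in H$ be the image of $g$ under the canonical map $B\to B^-/[B^-,B^-]=H$. Put
$$
X=\{(g,B,t)\in\tilde G\times H\mid g_B=t^{2\ell}\},\qquad \mathcal V=K\times_GX .
$$
Thus $X\to\tilde G$ is a Galois covering with group $H[2\ell]$, and $\mathcal V_x=X_{\kappa(x)}$.

**(D1)** There is an Azumaya algebra $\mathcal D$ of rank $\ell^{2N}$ on $\mathcal V$, together with a homomorphism $\tilde U\to\Gamma(\mathcal V,\mathcal D)$ of $\mathbf C[K\times H]$-algebras ([T1, Theorems 0.1, 0.2], [T2, Section 2]).

This is the sheaf of differential operators on the quantized flag manifold.

Let $\mathcal O_{\mathcal B}(\nu)$ be the line bundle attached to $\nu\in\Lambda$, ample for regular dominant $\nu$. We denote its first Chern class also by $\nu$. Write $\mathbf C[\Lambda]=\bigoplus_\mu\mathbf Ce(\mu)$, and put
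$$
\delta=\sum_{w\in W}\mathrm{sgn}(w)e(w\rho),\qquad \chi(\mu)=\delta^{-1}\sum_{w\in W}\mathrm{sgn}(w)e(w(\mu+\rho)).
$$
Regarding integrable modules over Lusztig's form as $U$-modules gives a ring homomorphism $\mathrm{res}:\mathbf C[\Lambda]^W\to R(1)$. The line bundles on the quantized flag manifold give the following objects.

**(D2)** For $\mu\in\Lambda$ there is a coherent $\mathcal D$-module $\mathcal O_\mu$ on $\{1\}\times\mathcal B\times\{\zeta^{\mu+\rho}\}\subset\mathcal V_1$. These satisfy $\mathcal O_{\mu+\ell\nu}\cong\mathcal O_\mu\otimes\mathcal O_{\mathcal B}(\nu)$ and $[R\Gamma(\mathcal O_\mu)]=\mathrm{res}\,\chi(\mu)$.

In the notation of [T1], $\mathcal O_\mu$ is the sheaf attached to the graded module $\bigoplus_\nu A_\zeta(\mu+\ell\nu)$. Its cohomology is the derived induction of the character $\mu$ [T2, Section 4], whose Euler characteristic is $\chi(\mu)$ ([APW], [An]).

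We need nothing about $\mathcal D$ beyond (D1) and (D2).

## 3. Correspondences

### 3.1

Let $X_1$, $X_2$ be smooth quasi-projective varieties, proper over a variety $S$. A class $c\in H_*(X_1\times_SX_2)$ defines maps
$$
c_s:H_*(X_{1,s})\to H_*(X_{2,s}),\qquad a\mapsto p_{2*}(p_1^*a\cap c)\qquad(s\in S),
$$
where $a$ is regarded as an element of $H^*(X_1,X_1\setminus X_{1,s})$. We call a family of maps *algebraic over $S$* if it has the form $(c_s)_{s\in S}$, with $c$ a linear combination of classes of closed subvarieties. These subvarieties may have different dimensions.

Direct images under $S$-morphisms are algebraic, and so are cap products with Chern classes. Algebraic families are closed under composition, external product and smooth base change ([CG, 2.7], [F, Chapter 19]).

**Lemma 3.1.** *Let $S'$ be a finite Galois covering of an open subset of $S$. Let $(\phi_{s'})$ be an algebraic family over $S'$ between the pull-backs of $X_1$ and $X_2$. Assume that $\phi_{s'}$ depends only on the image of $s'$ in $S$. Then $(\phi_{s'})$ is the pull-back of an algebraic family over $S$.*

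*Proof.* Averaging the defining cycle over the Galois group does not change the family. The averaged cycle descends to the open subset. Take its closure. ∎

**Lemma 3.2.** *Let $X_i$ be smooth, quasi-projective and proper over $S_i$ for $i=1,2$, and let $f:S_1\to S_2$ be smooth. Let $\mathcal Q$ be a bounded complex of vector bundles on $X_1\times X_2$ which is exact outside $X_1\times_{S_2}X_2$. Then there is an algebraic family $c_s:H_*(X_{1,s})\to H_*(X_{2,f(s)})$ over $S_1$ such that*
$$
c_s\tau(F)=\tau\bigl(Rp_{2*}(\mathcal Q\otimes p_1^*F)\bigr)
$$
*for every coherent sheaf $F$ on $X_{1,s}$.*

*Proof.* Let $\mathrm{ch}(F)\in H^*(X_1,X_1\setminus X_{1,s})$ be the localized Chern character. By [F, 18.3] (see also [CG, 5.11]) we have
$$
\tau(F)=\mathrm{ch}(F)\,\mathrm{Td}(X_1),\qquad \tau(\mathcal Q\otimes p_1^*F)=p_1^*\mathrm{ch}(F)\cap\tau(\mathcal Q),
$$
and $\tau$ commutes with proper direct images. So we may take $c=p_1^*\mathrm{Td}(X_1)^{-1}\cap\tau(\mathcal Q)$. ∎

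### 3.2

Let $G_{\rm rs}\subset G$ be the set of regular semisimple elements.

**Lemma 3.3.** *Let $X_i$ be a finite étale covering of $\tilde G_{J_i}$ for $i=1,2$. Every irreducible component of $X_1\times_GX_2$ has dimension $n$ and dominates $G$. Hence $c\mapsto(c_g)_{g\in G_{\rm rs}}$ identifies $H_{2n}(X_1\times_GX_2)$ with the space of morphisms between the local systems $H_0(X_{1,g})$ and $H_0(X_{2,g})$ on $G_{\rm rs}$. The same holds after base change to $K$.*

*Proof.* Partition $\tilde G_{J_1}\times_G\tilde G_{J_2}$ by the relative position of the two parabolic subgroups $P_1,P_2$. The pieces have the form $G\times^CC$, with $C=P_1\cap P_2$ acting on itself by conjugation. The group $C$ is connected and contains a maximal torus of $G$. So each piece is smooth and irreducible of dimension $n$, and it dominates $G$. The assertions follow. ∎

We call the elements of $H_{2n}(X_1\times_GX_2)$ *top classes*. They are algebraic, they preserve the homological degree, and they are closed under composition. By Lemma 3.3, an identity between top classes can be checked over $G_{\rm rs}$.

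The part of $\tilde G\times_G\tilde G$ lying over $G\setminus G_{\rm rs}$ has dimension less than $n$. This gives the usual smallness estimate
$$
\operatorname{codim}\{g\in G\mid\dim\mathcal B^g\ge k\}\ge2k+1\qquad(k\ge1).\tag{3.1}
$$

Over $G_{\rm rs}$ the map $X\to G$ is a Galois covering with group $\tilde W$. The subgroup $H[2]$ multiplies the coordinate $t$. For $g=ut^{2\ell}u^{-1}$, an element $w\in W$ acts by
$$
(g,\ uB^-u^{-1},\ t)\mapsto(g,\ uw^{-1}B^-wu^{-1},\ wt).
$$
By Lemma 3.3 we obtain an action of $\tilde W$ on every $H_*(X_g)$ by top classes. This is the Springer action.

We have $X_1=\mathcal B\times H[2\ell]$, and the Springer action on $H_*(\mathcal B)$ is the natural action on $H_*(G/H)$ [CG, 3.6]. Therefore
$$
w(a\otimes t)=\mathrm{sgn}(w)\,wa\otimes wt\qquad(w\in W,\ a\in H^*(\mathcal B),\ t\in H[2\ell]),\tag{3.2}
$$
where $W$ acts on the ring $H^*(\mathcal B)$ through its action on $\Lambda$.

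Each $X_g$ is a disjoint union of unipotent Springer fibers for the centralizer of the semisimple part of $g$. By [DLP], these have no odd homology, and their Chow groups map isomorphically onto their homology. Hence
$$
H_{\rm odd}(X_g)=0,\quad\text{and } \tau\text{ is bijective for }X_g.\tag{3.3}
$$

### 3.3

Let $\lambda\in\Xi$. The function $\lambda(t)^2$ is locally constant on $X_g$. Define
$$
\mathrm{pr}_\lambda:H_*(X_g)\to H_*(\mathcal P_\lambda^g)
$$
as multiplication by this function, followed by the direct image under the projection $\pi_\lambda:\mathcal B\to\mathcal P_\lambda$. Put
$$
\Sigma_\lambda=\mathrm{pr}_\lambda\circ\sum_{w\in W}w,\qquad \mathbf A(g)=\bigoplus_{\lambda\in\Xi}H_*(\mathcal P_\lambda^g).
$$
We obtain maps $\mathrm{pr}=(\mathrm{pr}_\lambda)$ and $\Sigma=(\Sigma_\lambda)$ from $H_*(X_g)$ to $\mathbf A(g)$. They commute with conjugation by $G$, and $\Sigma$ is $\tilde W$-invariant.

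To treat these maps as algebraic families, we introduce
$$
Y_\lambda=\{(g,P,z)\in\tilde G_\lambda\times\mathbf C^\times\mid z^\ell=\lambda_P(g)\}.
$$
An $\ell$-th root of unity $\omega$ acts on $Y_\lambda$ by multiplying $z$. The function $z$ is locally constant on the projective variety $Y_{\lambda,g}$. Let $\sigma:H_*(Y_{\lambda,g})\to H_*(\mathcal P_\lambda^g)$ be multiplication by $z$ followed by the direct image. Then $\sigma$ is bijective on the isotypic summand where $\omega_*$ acts as the scalar $\omega$, and it kills the other isotypic summands.

We always identify $H_*(\mathcal P_\lambda^g)$ with this summand. It then makes sense to speak of algebraic families of maps to or from $H_*(\mathcal P^g_\lambda)$. For example, $\mathrm{pr}_\lambda$ is induced by the morphism $X\to Y_\lambda$ with $z=\lambda(t)^2$. So it is given by a top class.

**Proposition 3.4.** *The map $\Sigma$ restricts to an isomorphism $H_*(X_g)^{\tilde W}\to\mathbf A(g)$. Its inverse $\Sigma^{-1}$ is algebraic over $G$. In particular $H_{\rm odd}(\mathcal P_\lambda^g)=0$.*

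*Proof.* By Lemma 3.3 it suffices to prove bijectivity for regular $g\in H$. Each $\tilde W$-orbit in $X_g$ contains a point $(g,B^-,t)$. The orbits are parametrized by the elements $h=t^2$, which satisfy $h^\ell=g$. We have
$$
\Sigma_\lambda[(g,B^-,t)]=|W_\lambda|\sum_{v\in W/W_\lambda}(v\lambda)(h)\,[vP_\lambda v^{-1}].\tag{3.4}
$$
By Lemma 2.1 the matrix $\bigl((v\lambda)(h)\bigr)$ is the character table of $H[\ell]$, up to rescaling of rows. So it is invertible. ∎

## 4. Rigidity

### 4.1

For an invertible function $f$ on a variety, let $\mathcal L(f^{1/k})$ be the rank one local system spanned by the branches of $f^{1/k}$.

**Lemma 4.1.** *Let $Z\to Z'$ be a morphism, and let $f$ be an invertible function on $Z$. Assume that each non-empty fiber is a torsor under a linear algebraic group $C$, which may depend on the fiber. Assume further that $f$ transforms on this fiber by a character of $C$ whose restriction to some torus $T\subset C$ is not a $k$-th power. Then $H_*(Z,\mathcal L(f^{\pm1/k}))=0$.*

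*Proof.* A non-trivial rank one local system on $T$ has no compactly supported cohomology. Apply base change first to $C\to C/T$ and then to $Z\to Z'$. This shows $H_c^*(Z,\mathcal L(f^{\mp1/k}))=0$. Now take duals. ∎

**Lemma 4.2.** *The algebra $H^*(\tilde G_J)$ is generated by $H^*(\mathcal P_J)$ and classes of odd degree. The algebra $H^*(\tilde G_J\times_{\mathcal P_J}\tilde G_J)$ is generated by the two copies of $H^*(\tilde G_J)$.*

*Proof.* The algebra $H^*(P_J)$ is an exterior algebra on $r$ generators of odd degree. The fixed point set of $H$ acting on $P_J$ by conjugation is $H$, which has the same total Betti number $2^r$. So the conjugation action is equivariantly formal, and the generators extend to $\tilde G_J=G\times^{P_J}P_J$. Both assertions now follow from the Leray–Hirsch theorem. ∎

### 4.2

**Proposition 4.3.** *Let $\lambda\in\Xi$, and let $\phi_g:H_*(X_g)\to H_*(\mathcal P_\lambda^g)$ be algebraic over $G$. If $\phi_1=0$, then $\phi_g=0$ for all $g$.*

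*Proof.* Fix $\theta\in\Lambda$. It is enough to consider $\phi_g$ on the summand of $H_*(X_g)$ where the deck group $H[2\ell]$ acts by $\theta$. Only one isotypic component of the defining class contributes. It lies in $E=H_*(Z,\mathcal L)$, where
$$
Z=\{(g,B,P)\in G\times\mathcal B\times\mathcal P_\lambda\mid g\in B\cap P\},
$$
and $\mathcal L$ is $\mathcal L(f^{1/2\ell})$ or its dual, with $f=\theta(g_B)\lambda_P(g)^{-2}$.

For $v\in W/W_\lambda$ let $Z_v\subset Z$ be the piece where $(B,P)$ is conjugate to $(B^-,vP_\lambda v^{-1})$. Apply Lemma 4.1 to the projection $(g,B,P)\mapsto(B,P)$. It gives $H_*(Z_v,\mathcal L)=0$ unless $\theta\equiv2v\lambda$ modulo $2\ell\Lambda$. By Lemma 2.1 at most one $v$ satisfies this congruence. If none does, then $E=0$ and we are done.

Otherwise $E\cong H_*(Z_v,\mathcal L)$ as a graded $H^*(\tilde G)$-module. The variety $Z_v$ is smooth of dimension $n$, and $\mathcal L$ is trivial on it. The map $Z_v\to\tilde G$ is a homotopy equivalence, because $B\cap P$ is a connected subgroup of $B$ containing a maximal torus. So $E$ is free of rank one over $H^*(\tilde G)$, and any non-zero element of degree $2n$ generates it.

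Consider the class
$$
a_\theta=\sum_{t\in H[2\ell]}\theta(t)^{-1}[\mathrm{pt}]\otimes t\in H_0(X_1).
$$
By (3.2) we have $\Sigma_\lambda(a_\theta)=(2\ell)^r|W_\lambda|\,[\mathrm{pt}]\ne0$. Therefore the relevant component of the top class defining $\Sigma_\lambda$ generates $E$.

It follows that there is $\gamma\in H^*(\tilde G)$ such that $\phi_g(a)=\Sigma_\lambda(\gamma\cap a)$ on the $\theta$-summand, for all $g$. By Lemma 4.2 and (3.3) we may take $\gamma\in H^*(\mathcal B)$. If $\gamma\neq0$, Poincaré duality gives a class $a$ in the $\theta$-summand of $H_*(X_1)$ with $\gamma\cap a=a_\theta$. This contradicts $\phi_1=0$. ∎

### 4.3

**Proposition 4.4.** *Let $\lambda_1,\lambda_2,\lambda_3\in\Xi$, and let*
$$
\phi_{g_1,g_2}:H_*(\mathcal P_{\lambda_1}^{g_1})\otimes H_*(\mathcal P_{\lambda_2}^{g_2})\to H_*(\mathcal P_{\lambda_3}^{g_1g_2})
$$
*be algebraic over $G\times G$. Then $\phi=0$ unless $\lambda_1=\lambda_2=\lambda_3$. If all three equal $\lambda$, there is $\gamma\in H^*(\mathcal P_\lambda)$ such that*
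$$
\phi_{g_1,g_2}(a\otimes b)=\gamma\cap(a\cdot b)\qquad\text{for all }g_1,g_2,a,b .
$$

*Proof.* The family is defined by a class in $H_*(Z,\mathcal L)$, where
$$
Z=\{(g_1,g_2,P_1,P_2,P_3)\mid P_i\in\mathcal P_{\lambda_i},\ g_1\in P_1,\ g_2\in P_2,\ g_1g_2\in P_3\},
$$
and $\mathcal L$ is $\mathcal L(f^{1/\ell})$ or its dual, with
$$
f=\lambda_{1,P_1}(g_1)\,\lambda_{2,P_2}(g_2)\,\lambda_{3,P_3}(g_1g_2)^{-1}.
$$

For $i\neq j$ the group $P_i\cap P_j$ contains a maximal torus of $G$. On this torus the character $\lambda_{i,P_i}\lambda_{j,P_j}^{-1}$ is conjugate to $\lambda_i-v\lambda_j$, where $v\in W$ represents the relative position of $P_i$ and $P_j$. By Lemma 2.1 it is an $\ell$-th power only if $(\lambda_i,P_i)=(\lambda_j,P_j)$.

First consider the open part of $Z$ where $(\lambda_1,P_1)\ne(\lambda_2,P_2)$, and map it to $(g_1g_2,P_1,P_2,P_3)$. The non-empty fibers are torsors under $P_1\cap P_2$, acting by $(g_1,g_2)\mapsto(g_1u,u^{-1}g_2)$. By Lemma 4.1 this part has no homology with coefficients in $\mathcal L$.

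Next consider the part where $(\lambda_1,P_1)=(\lambda_2,P_2)\ne(\lambda_3,P_3)$, and map it to $(g_1,P_2,P_3)$. The fibers are torsors under $P_2\cap P_3$, acting by $g_2\mapsto g_2u$. This part has no homology either. This proves the first assertion.

Now let all $\lambda_i$ equal $\lambda$. By the above, the defining class comes from the closed subset
$$
Z^0=\{P_1=P_2=P_3\}=\tilde G_\lambda\times_{\mathcal P_\lambda}\tilde G_\lambda .
$$
This is a smooth variety, and $f=1$ on it. So $\phi$ is induced by $\gamma\cap[Z^1]$ for some $\gamma\in H^*(Z^0)$. Here $Z^1\subset Y_\lambda\times Y_\lambda\times Y_\lambda$ is the covering of $Z^0$ on which $z_3=z_1z_2$.

The subvariety $Z^0\subset\tilde G_\lambda\times\tilde G_\lambda$ is the inverse image of the diagonal under a smooth map to $\mathcal P_\lambda\times\mathcal P_\lambda$. Hence intersecting $a\times b$ with $Z^0$ gives the intersection product of $a$ and $b$ in $\mathcal P_\lambda$. The relation $z_3=z_1z_2$ makes this compatible with the identifications $\sigma$. Thus $\phi(a\otimes b)$ is obtained by capping the intersection product in $H_*(\mathcal P_\lambda^{g_1}\cap\mathcal P_\lambda^{g_2})$ with the restriction of $\gamma$.

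By Proposition 3.4, classes of odd degree on $\tilde G_\lambda$ restrict to zero on each $\mathcal P_\lambda^{g_i}$. So by Lemma 4.2 we may replace $\gamma$ by an element of $H^*(\mathcal P_\lambda)$. ∎

## 5. Localization

### 5.1

Let $K_{\rm reg}$ be the set of $x\in K$ with $\kappa(x)$ regular, and let $\mathcal V_{\rm reg}$ be its inverse image in $\mathcal V$. An element $g$ is regular exactly when $\mathcal B^g$ is finite. So by (3.1) the complements of $K_{\rm reg}$ and $\mathcal V_{\rm reg}$ have codimension at least two.

On the regular locus the Steinberg map is smooth, and $\tilde G$ coincides with $G\times_{H/W}H$ [S1]. Hence $\mathcal V_{\rm reg}=K_{\rm reg}\times_{H/W}H$, and the center of $U$ is smooth over $K_{\rm reg}$. By (U3), $\tilde U$ defines an Azumaya algebra of rank $\ell^{2N}$ on $\mathcal V_{\rm reg}$. A homomorphism between Azumaya algebras of equal rank is bijective. Therefore
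$$
\tilde U|_{\mathcal V_{\rm reg}}\cong\mathcal D|_{\mathcal V_{\rm reg}}.\tag{5.1}
$$

**Theorem 5.1.** *The natural map $\tilde U\to R\Gamma(\mathcal V,\mathcal D)$ is an isomorphism.*

*Proof.* The sheaf $\mathcal D$ is locally free on $\mathcal V$, and $\tilde U$ is free over $\mathbf C[K]$. So (5.1) and the codimension estimates give $H^0(\mathcal V,\mathcal D)=\tilde U$.

Regard $C=R\Gamma(\mathcal V,\mathcal D)$ as a complex of $\mathbf C[K]$-modules, and write $C^\vee=R\mathrm{Hom}(C,\mathbf C[K])$. The canonical bundles of $K$ and $\tilde G$ are trivial, and hence so is that of $\mathcal V$. The trace form makes the vector bundle $\mathcal D$ self-dual. Since $\dim\mathcal V=\dim K$, Grothendieck duality gives $C^\vee\cong C$.

Suppose that $i\ge1$ is minimal with $H^i(C)\ne0$, and let $C'$ be the cone of $\tilde U\to C$. By (3.1), for $k\ge1$ the support of $H^k(C)$ has codimension at least $2k+1$. Hence
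$$
\mathrm{Ext}^j(H^k(C),\mathbf C[K])=0\qquad(j\le2k).
$$
It follows that the cohomology of $C'^\vee$ lies in degrees at least $i+1$. On the other hand $\tilde U^\vee$ lies in degree $0$. The triangle $C'^\vee\to C^\vee\to\tilde U^\vee$ now gives $H^i(C^\vee)=0$. This contradicts $C^\vee\cong C$. ∎

### 5.2

Let $x\in K$. We define linear maps
$$
\Psi_x:R(x)\to H_*(\mathcal V_x),\qquad \Phi_x:H_*(\mathcal V_x)\to R(x)
$$
by
$$
\Psi_x[M]=\tau(\mathcal D\otimes^L_UM),\qquad \Phi_x\bigl(\mathrm{ch}(\mathcal D)\cap\tau(F)\bigr)=[R\Gamma(\mathcal D\otimes_{\mathcal O}F)].\tag{5.2}
$$
Here $F$ is a coherent sheaf on $\mathcal V_x$. The first map is defined because of (U3). The second is defined because of (3.3) and because $\mathrm{ch}(\mathcal D)$ is invertible.

Let $\mathcal M$ be a coherent $\mathcal D$-module on $\mathcal V_x$. The Azumaya property gives $\mathcal D\otimes\mathcal D^{\rm op}\cong\mathcal D\otimes\mathcal D^\vee$ as left $\mathcal D\otimes\mathcal D^{\rm op}$-modules. Hence $\mathcal D\otimes_{\mathcal O}\mathcal M\cong\mathcal M\otimes_{\mathcal O}\mathcal D$, where $\mathcal D$ acts on the first factor on both sides. Multiplying by the inverse of the class of the vector bundle $\mathcal D$, we obtain
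$$
\Phi_x\tau(\mathcal M)=[R\Gamma(\mathcal M)].\tag{5.3}
$$
By Theorem 5.1 we have $R\Gamma(\mathcal D\otimes_U^LM)\cong M^{\oplus m}$. Therefore
$$
\Phi_x\Psi_x=m\cdot\mathrm{id}.\tag{5.4}
$$

For $\epsilon\in H[2]$ let $\mathbf C_\epsilon$ be the one-dimensional $U_\epsilon$-module on which $k_\mu$ acts by $\mu(\epsilon)$.

**Lemma 5.2.**

(i) *$\Phi_x$ is invariant under the subgroup $H[2]$ of $\tilde W$.*

(ii) *Let $\epsilon,\epsilon'\in H[2]$. Under both $\Phi$ and $\Psi$, the map $M\mapsto\mathbf C_\epsilon\otimes M\otimes\mathbf C_{\epsilon'}$ from $R(x)$ to $R(\epsilon x\epsilon')$ corresponds to conjugation by $\epsilon$ from $H_*(X_{\kappa(x)})$ to $H_*(X_{\epsilon\kappa(x)\epsilon})$.*

*Proof.* By (5.1), $\mathcal D$ is the direct image of $\tilde U|_{\mathcal V_{\rm reg}}$ under the open embedding into $\mathcal V$. So any pair of compatible automorphisms of $\tilde U$ and $\mathcal V$ extends to $\mathcal D$.

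For (i), use the automorphism $t\mapsto\epsilon t$, which fixes $U$.

In (ii), the functor is the twist by an automorphism of $U$ which multiplies the generators by signs. It acts on $\mathbf C[K]$ through $x\mapsto\epsilon x\epsilon'$. It commutes with the Harish-Chandra projection and fixes each $k_{2\mu}$, so it fixes $Z_{\rm Har}$. It is therefore compatible with the automorphism $(x,B,t)\mapsto(\epsilon x\epsilon',\epsilon B\epsilon,t)$ of $\mathcal V$. ∎

**Lemma 5.3.**

(i) *The family $a\otimes b\mapsto\Psi_{xy}(\Phi_x(a)\otimes\Phi_y(b))$ is algebraic over $K\times K$.*

(ii) *The family $\Psi_x\Phi_x$ is algebraic over $K$. It is the sum of $\sum_{w\in\tilde W}w$ and an operator which lowers the degree.*

*Proof.* The Hopf algebra $U$ has finite global dimension, and $U\otimes U^{\rm op}$ is noetherian. So $U$ has a finite resolution $\mathbf P$ by finitely generated projective bimodules.

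(i) Let $\mathcal D_i$ be the pull-back of $\mathcal D$ from the $i$-th factor of $\mathcal V^3$. Let $U$ act on $\mathcal D_1\otimes\mathcal D_2$ through the comultiplication, and put
$$
\mathcal Q=\mathcal D_3\otimes_U\mathbf P\otimes_U(\mathcal D_1\otimes\mathcal D_2),
$$
where all tensor products are also taken over $\mathcal O_{\mathcal V^3}$. This is a bounded complex of vector bundles. Its fiber at a point $(v_1,v_2,v_3)$ over $(x_1,x_2,x_3)\in K^3$ computes
$$
\mathrm{Tor}^U(\mathcal D(v_3),\mathcal D(v_1)\otimes\mathcal D(v_2)),
$$
which vanishes unless $x_3=x_1x_2$. The integral transform with kernel $\mathcal Q$ sends $F\boxtimes F'$ to
$$
\mathcal D\otimes_U^L\bigl(R\Gamma(\mathcal D\otimes F)\otimes R\Gamma(\mathcal D\otimes F')\bigr).
$$
So (i) follows from (5.2) and Lemma 3.2, applied to the multiplication $K\times K\to K$.

(ii) The first assertion is proved in the same way, using $\mathcal D_2\otimes_U\mathbf P\otimes_U\mathcal D_1$ on $\mathcal V^2$. By Lemma 3.3 the defining class is the sum of a top class and classes of smaller dimension. The latter lower the degree.

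To find the top class we may assume that $\kappa(x)\in G_{\rm rs}$. Let $v\in\mathcal V_x$, and let $M$ be the irreducible $\mathcal D(v)$-module. By (5.3) we have $\Phi_x[v]=\ell^{-N}[M]$. By (5.1),
$$
\mathcal D\otimes_U^LM=\mathbf C[H]\otimes_{Z_{\rm Har}}M .
$$
This sheaf has length $\ell^N$ at each point of the free orbit $\tilde Wv$. Hence $\Psi_x\Phi_x[v]=\sum_{w\in\tilde W}[wv]$. ∎

### 5.3

**Lemma 5.4.** *For $\mu\in\Lambda$ we have $\tau(\mathcal O_\mu)=\ell^Ne^{(\mu+\rho)/\ell}\otimes\zeta^{\mu+\rho}$.*

*Proof.* By (D2) and Weyl's dimension formula,
$$
\int_{\mathcal B}e^\nu\,\tau(\mathcal O_\mu)=\dim\chi(\mu+\ell\nu)=\int_{\mathcal B}e^{\mu+\rho+\ell\nu}=\ell^N\int_{\mathcal B}e^\nu e^{(\mu+\rho)/\ell}.
$$
The classes $e^\nu$ with $\nu\in\Lambda$ span $H^*(\mathcal B)$. ∎

**Proposition 5.5.** *For every $x\in K$ the map $\Phi_x$ is $\tilde W$-invariant, and it restricts to an isomorphism $H_*(\mathcal V_x)^{\tilde W}\to R(x)$.*

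*Proof.* We first show that $\Phi_1$ is invariant. Write $w\circ\mu=w(\mu+\rho)-\rho$. By (3.2) and Lemma 5.4 we have
$$
w\tau(\mathcal O_\mu)=\mathrm{sgn}(w)\,\tau(\mathcal O_{w\circ\mu})\qquad(w\in W).
$$
Since $\chi(w\circ\mu)=\mathrm{sgn}(w)\chi(\mu)$, it follows from (D2) and (5.3) that $\Phi_1w\tau(\mathcal O_\mu)=\Phi_1\tau(\mathcal O_\mu)$. The classes $\tau(\mathcal O_\mu)$ and their translates by $H[2]$ span $H_*(\mathcal V_1)$. So $\Phi_1$ is invariant by Lemma 5.2 (i).

Now fix $w\in\tilde W$. The family $\mathrm{pr}\circ\Psi_x\Phi_x\circ(w-1)$ is algebraic over $K$ by Lemma 5.3. It depends only on $\kappa(x)$ by Lemma 5.2 (ii). By Lemma 3.1 it extends to an algebraic family over $G$. This family vanishes at $1$, and hence everywhere by Proposition 4.3.

To conclude that $\Phi_x(w-1)=0$, we show that $\mathrm{pr}\circ\Psi_x$ is injective. Let $0\neq\xi\in R(x)$ and $a=\Psi_x\xi$. By (5.4) we have $a\ne0$ and $\Psi_x\Phi_xa=ma$. By Lemma 5.3 (ii), the non-zero homogeneous component $a'$ of $a$ of highest degree is $\tilde W$-invariant. So $\mathrm{pr}(a')=|W|^{-1}\Sigma(a')$, which is non-zero by Proposition 3.4. As $\mathrm{pr}$ preserves degrees, $\mathrm{pr}(a)\ne0$.

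Thus $\Phi_x$ is invariant. It is surjective by (5.4), and so is its restriction to the invariants. If $a\ne0$ is invariant, then $\Psi_x\Phi_xa$ has the same leading term as $ma$. So the restriction is also injective. ∎

## 6. Main result

### 6.1

For $\lambda\in\Xi$ define a ring homomorphism
$$
E_\lambda:\mathbf C[\Lambda]\to H^*(\mathcal B),\qquad e(\mu)\mapsto\zeta^{2(\lambda,\mu)}e^{\mu/\ell}.
$$
It is $W_\lambda$-equivariant. Hence it maps $\mathbf C[\Lambda]^W$ into $H^*(\mathcal B)^{W_\lambda}=H^*(\mathcal P_\lambda)$. Our Weyl denominator is
$$
d_\lambda=\pi_{\lambda*}E_\lambda(\delta)=\pi_{\lambda*}\prod_{\alpha\in\Delta^+}\bigl(\zeta^{(\lambda,\alpha)}e^{\alpha/2\ell}-\zeta^{-(\lambda,\alpha)}e^{-\alpha/2\ell}\bigr)\in H^*(\mathcal P_\lambda).
$$

**Lemma 6.1.** *The class $d_\lambda$ is invertible. Its constant term is $|W_\lambda|\,c_\lambda$, where*
$$
c_\lambda=\ell^{-|\Delta_\lambda^+|}\prod_{\alpha\in\Delta^+\setminus\Delta_\lambda^+}\bigl(\zeta^{(\lambda,\alpha)}-\zeta^{-(\lambda,\alpha)}\bigr).
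$$

*Proof.* The class $\prod_{\alpha\in\Delta_\lambda^+}\alpha$ has integral $|W_\lambda|$ along the fibers of $\pi_\lambda$. This gives the constant term. If $\zeta^{2(\lambda,\alpha)}=1$ for some $\alpha\in\Delta^+$, then the reflection in $\alpha$ fixes $\lambda$ modulo $\ell\Lambda$. By Lemma 2.1 this forces $\alpha\in\Delta_\lambda^+$. So $c_\lambda\ne0$. ∎

### 6.2

We can now state and prove the precise form of Theorem 1.2.

**Theorem 6.2.**

(i) *For each $x\in K$ there is a unique linear map $\mathrm{Ch}:R(x)\to\mathbf A(\kappa(x))$ such that*
$$
\mathrm{Ch}_\lambda\bigl(R\Gamma(\mathcal M)\bigr)=\frac1{\ell^N d_\lambda}\cap\sum_{w\in W}\mathrm{pr}_\lambda\bigl(w\,\tau(\mathcal M)\bigr)\tag{6.1}
$$
*for every coherent $\mathcal D$-module $\mathcal M$ on $\mathcal V_x$. It is bijective.*

(ii) *We have $\mathrm{Ch}_0=\dim$, and $\mathrm{Ch}_\lambda(\mathrm{res}f)=E_\lambda(f)$ for $f\in\mathbf C[\Lambda]^W$.*

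(iii) *For $\xi\in R(x)$ and $\xi'\in R(y)$ we have $\mathrm{Ch}_\lambda(\xi\otimes\xi')=\mathrm{Ch}_\lambda(\xi)\cdot(x_-)_*\mathrm{Ch}_\lambda(\xi')$.*

*Proof.* (i) By Propositions 3.4 and 5.5 there is a unique isomorphism $\nu_x=(\nu_{x,\lambda}):R(x)\to\mathbf A(\kappa(x))$ with $\nu_x\Phi_x=\Sigma$. Put
$$
\mathrm{Ch}_\lambda=(\ell^Nd_\lambda)^{-1}\cap\nu_{x,\lambda}.
$$
Then (6.1) follows from (5.3). Uniqueness holds because the classes $[R\Gamma(\mathcal M)]$ span $R(x)$.

(ii) By (3.2), Lemma 5.4 and the projection formula,
$$
\nu_{1,\lambda}(\mathrm{res}\,\chi(\mu))=\ell^N\pi_{\lambda*}E_\lambda(\delta\chi(\mu))=\ell^Nd_\lambda\,E_\lambda(\chi(\mu)).\tag{6.2}
$$
This gives the second assertion. For the first, note that $d_0=|W|\ell^{-N}$, and that $\mathrm{pr}_0\circ w=\mathrm{pr}_0$ by Lemma 3.3. So for $\lambda=0$ the right side of (6.1) is the Euler characteristic of $\mathcal M$.

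(iii) For $(x,y)\in K\times K$ put $g_1=\kappa(x)$ and $g_2=x_-\kappa(y)x_-^{-1}$. By (1.1) we have $g_1g_2=\kappa(xy)$. Hence $(x,y)\mapsto(g_1,g_2)$ is a Galois covering of an open subset of $G\times G$. Its deck transformations are
$$
(x,y)\mapsto(x\epsilon,\ \epsilon y\epsilon')\qquad(\epsilon,\epsilon'\in H[2]).
$$
Define $\phi_{x,y}:\mathbf A(g_1)\otimes\mathbf A(g_2)\to\mathbf A(g_1g_2)$ by
$$
\phi_{x,y}\bigl(\nu_x(\xi)\otimes(x_-)_*\nu_y(\xi')\bigr)=\nu_{xy}(\xi\otimes\xi').
$$
We have $\nu_x^{-1}=\Phi_x\Sigma^{-1}$, and $\nu_x=m^{-1}\Sigma\Psi_x$ by (5.4). So $\phi$ is algebraic over $K\times K$, by Lemma 5.3 (i) and Proposition 3.4.

Apply a deck transformation, and replace $\xi$ by $\xi\otimes\mathbf C_\epsilon$ and $\xi'$ by $\mathbf C_\epsilon\otimes\xi'\otimes\mathbf C_{\epsilon'}$. By Lemma 5.2 (ii), none of the three classes in the definition of $\phi$ changes. Hence $\phi_{x,y}$ depends only on $(g_1,g_2)$. By Lemma 3.1 it extends to an algebraic family over $G\times G$.

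Proposition 4.4 now gives classes $\gamma_\lambda\in H^*(\mathcal P_\lambda)$, independent of $x$ and $y$, such that
$$
\nu_{xy,\lambda}(\xi\otimes\xi')=\gamma_\lambda\cap\bigl(\nu_{x,\lambda}(\xi)\cdot(x_-)_*\nu_{y,\lambda}(\xi')\bigr).
$$
Take $x=y=1$, and let $\xi=\xi'$ be the trivial module. By (6.2) we get $\ell^Nd_\lambda=\gamma_\lambda(\ell^Nd_\lambda)^2$. So $\gamma_\lambda=(\ell^Nd_\lambda)^{-1}$, which proves (iii). ∎

### 6.3

We now extract the multiplicities. Let $M$ and $M'$ be finite-dimensional modules over $U_x$ and $U_y$ respectively, and put
$$
b_\lambda=\mathrm{Ch}_\lambda(M)\cdot(x_-)_*\mathrm{Ch}_\lambda(M').
$$
For an irreducible $U_{xy}$-module $L$, choose a primitive idempotent $e\in U_{xy}$ with $eL\ne0$. Let $\mathcal E_L$ be the vector bundle $e\mathcal D|_{\mathcal V_{xy}}$.

**Corollary 6.3.** *We have*
$$
[M\otimes M':L]=\ell^N\int_{\mathcal V_{xy}}\frac{\mathrm{ch}(\mathcal E_L)}{\mathrm{ch}(\mathcal D)}\cap\Sigma^{-1}\bigl((d_\lambda\cap b_\lambda)_{\lambda\in\Xi}\bigr).
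$$

*Proof.* The multiplicity of $L$ in $R\Gamma(\mathcal D\otimes F)$ is the Euler characteristic of $\mathcal E_L\otimes F$. By (5.2), the multiplicity of $L$ in $\Phi_{xy}(a)$ is therefore $\int\mathrm{ch}(\mathcal E_L)\,\mathrm{ch}(\mathcal D)^{-1}\cap a$. Now apply Theorem 6.2 and $\nu_{xy}^{-1}=\Phi_{xy}\Sigma^{-1}$. ∎

The formula is especially simple when $\kappa(xy)=usu^{-1}$ with $s\in H$ regular. We still make no assumption on $x$ or $y$ separately. In this case $U_{xy}$ is semisimple by (U2) and (U3). Its irreducible modules $L_h$ are indexed by the elements $h\in H$ with $h^\ell=s$. The Harish-Chandra center acts on $L_h$ through any $t$ with $t^2=h$.

The class $b_\lambda$ is now a linear combination of the points $uvP_\lambda v^{-1}u^{-1}$ with $v\in W/W_\lambda$. Its coefficients $b_{\lambda,v}$ are local intersection numbers.

**Corollary 6.4.** *In this situation $L_h$ occurs in $M\otimes M'$ with multiplicity*
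$$
\ell^{-r}\sum_{\lambda\in\Xi}c_\lambda\sum_{v\in W/W_\lambda}b_{\lambda,v}\,(v\lambda)(h)^{-1}.
$$

*Proof.* By (3.4), (6.1) and Lemma 6.1, the coefficient of the $v$-th point in $\mathrm{Ch}_\lambda(L_h)$ is $c_\lambda^{-1}(v\lambda)(h)$. Apply Fourier inversion on $H[\ell]$. ∎

If $\dim M=\dim M'=\ell^N$, the term with $\lambda=0$ equals $\ell^{N-r}$. This is the generic multiplicity of [DPRR]. The other terms come from the proper parabolic subgroups which contain both $\kappa(x)$ and $\kappa(xy)$.

### 6.4

*Proof of Corollary 1.3.* For any finite-dimensional $U_1$-module $V$ we have $U_x\otimes V\cong U_x^{\oplus\dim V}$. So Theorem 6.2 gives
$$
(E_\lambda(f)-f(1))\cap\mathrm{Ch}_\lambda(U_x)=0\qquad(f\in\mathbf C[\Lambda]^W).
$$
The constant term of $E_\lambda(f)$ is $f(\zeta^{2\lambda})$. If $\lambda\ne0$, it differs from $f(1)$ for a suitable $f$. Hence $\mathrm{Ch}_\lambda(U_x)=0$ for $\lambda\ne0$. Since $\mathrm{Ch}_0=\dim$ and $\dim U_x=\ell^{\dim G}$, it remains to prove that $\mathrm{Ch}_\lambda(M_1\otimes\dots\otimes M_k)=0$ for $\lambda\ne0$.

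Put $g_i=\kappa(x_1\cdots x_{i-1})^{-1}\kappa(x_1\cdots x_i)$. By (1.1) this element is conjugate to $\kappa(x_i)$. By Theorem 6.2, the class in question is an intersection product of classes on the subvarieties $\mathcal P_\lambda^{g_i}$.

In case (a) these subvarieties have no common point.

For cases (b) and (c), note that $\mathcal P_\lambda^g$ is finite when $g$ is regular, and has positive codimension when $g$ is not central. Also $\dim\mathcal P_\lambda\le N$. So in both cases the sum of the codimensions exceeds $\dim\mathcal P_\lambda$, and the product vanishes. ∎

The bound in (c) cannot be made independent of $G$. Let $G=SL_{r+1}$, and let $\kappa(x_1),\dots,\kappa(x_r)$ be transvections. For a suitable $\lambda$ the variety $\mathcal P_\lambda$ is a projective space of dimension $r$, and each $\mathcal P_\lambda^{g_i}$ is a hyperplane. The product of $r$ hyperplane classes is not zero. Since $\mathrm{Ch}$ is surjective, there are irreducible modules $M_1,\dots,M_r$ for which the conclusion of Corollary 1.3 fails.

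## References

[An] H. H. Andersen, The strong linkage principle for quantum groups at roots of 1, J. Algebra 260 (2003).

[APW] H. H. Andersen, P. Polo, K. Wen, Representations of quantum algebras, Invent. Math. 104 (1991).

[Ar] D. Arnaudon, Composition of kinetic momenta: the $U_q(sl(2))$ case, Comm. Math. Phys. 159 (1994).

[BK] E. Backelin, K. Kremnizer, Localization for quantum groups at a root of unity, J. Amer. Math. Soc. 21 (2008).

[BM] R. Bezrukavnikov, I. Mirković, Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution, Ann. of Math. 178 (2013).

[BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, Ann. of Math. 167 (2008).

[BG] K. A. Brown, K. R. Goodearl, Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension, J. Algebra 198 (1997).

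[CG] N. Chriss, V. Ginzburg, Representation theory and complex geometry, Birkhäuser, 1997.

[DK] C. De Concini, V. G. Kac, Representations of quantum groups at roots of 1, Progr. Math. 92, Birkhäuser, 1990.

[DLP] C. De Concini, G. Lusztig, C. Procesi, Homology of the zero-set of a nilpotent vector field on a flag manifold, J. Amer. Math. Soc. 1 (1988).

[DP] C. De Concini, C. Procesi, Quantum groups, Lecture Notes in Math. 1565, Springer, 1993.

[DPRR] C. De Concini, C. Procesi, N. Reshetikhin, M. Rosso, Hopf algebras with trace and representations, Invent. Math. 161 (2005).

[F] W. Fulton, Intersection theory, second edition, Springer, 1998.

[L1] G. Lusztig, Character sheaves I–V, Adv. Math. (1985–1986).

[L2] G. Lusztig, Bases in equivariant $K$-theory II, Represent. Theory 3 (1999).

[SS] T. A. Springer, R. Steinberg, Conjugacy classes, Lecture Notes in Math. 131, Springer, 1970.

[S1] R. Steinberg, Regular elements of semisimple algebraic groups, Publ. Math. IHÉS 25 (1965).

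[S2] R. Steinberg, On a theorem of Pittie, Topology 14 (1975).

[T1] T. Tanisaki, Differential operators on quantized flag manifolds at roots of unity, Adv. Math. 230 (2012); arXiv:1002.0113.

[T2] T. Tanisaki, Differential operators on quantized flag manifolds at roots of unity II, Nagoya Math. J. 214 (2014); arXiv:1101.5848.

[T3] T. Tanisaki, Differential operators on quantized flag manifolds at roots of unity III, arXiv:2006.11491.

[T4] T. Tanisaki, Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity, arXiv:2109.03319.

[T5] T. Tanisaki, The Koszul complex and a certain induced module for a quantum group, arXiv:2212.12625.
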